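\documentclass{llncs}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\psd}{\mathbb{S}_+}
\newcommand{\trans}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\noise}{\mathcal{N}}
\DeclareMathOperator{\xcs}{xc_{SDP}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}
\spnewtheorem{numclaim}{Claim}{\itshape}{\rmfamily}

\title{On 0/1 polytopes with nearly maximal\\ semidefinite extension complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Bri\"et, Dadush and Pokutta proved by counting that some 0/1 polytope in $\R^n$ has semidefinite extension complexity $\Omega(2^{n/4}/(n\log n)^{1/4})$, roughly the fourth root of its number of vertices. We strengthen this theorem in two ways. First, we raise the bound to $\Omega(2^{n/4}/(\log n)^{1/4})$ for almost all 0/1 polytopes. Second, we remove the fourth root for sparse vertex sets. If $N\to\infty$ and $N=2^{o(n)}$, then almost every 0/1 polytope with $N$ vertices has semidefinite extension complexity $N^{1-o(1)}$, where the exponent $1$ is optimal. The second bound holds whenever all Hamming distances between vertices are close to $n/2$, so it also has explicit instances. Its proof rests on a hypercontractive inequality for Gram matrices.
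\end{abstract}

\section{Introduction}

A polytope with very many facets may still be the shadow of a much simpler convex set. When this happens, a small linear or semidefinite program optimizes over it. Lower bounds on extended formulations mark the limits of this method. They need no complexity theoretic assumption, and they allow arbitrary real coefficients.

The \emph{semidefinite extension complexity} $\xcs(P)$ of a polytope $P$ is the least $r$ such that $P$ is an affine image of an affine slice of the cone of $r\times r$ positive semidefinite (PSD) matrices. Allowing only diagonal matrices gives the linear extension complexity. A polytope with $N$ vertices is an image of a simplex, so both quantities are at most $N$.

It is natural to ask how much a semidefinite program can save over this trivial formulation for a typical 0/1 polytope. Bri\"et, Dadush and Pokutta~\cite{BDP} showed that some $X\subseteq\{0,1\}^n$ satisfies
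\begin{equation}\label{eq:BDP}
\xcs(\conv X)=\Omega\left(\frac{2^{n/4}}{(n\log n)^{1/4}}\right),
\end{equation}
and their proof applies to almost all $X$. The exponent reflects the roughly $r^4$ coefficients of a formulation of size $r$. The denominator reflects the number of bits to which each coefficient is rounded.

\subsection{Related work}

Yannakakis~\cite{Yan} expressed linear extension complexity through matrix factorizations, and the semidefinite version is due to \cite{FMPTW,GPT}. The counting method goes back to Rothvo\ss~\cite{Rot}, who proved a lower bound of $2^{n/2-o(n)}$ in the linear case. Averkov, Kaibel and Weltge~\cite{AKW} gave a geometric version for general families of polytopes, which for 0/1 polytopes also falls short of $2^{n/4}$ by a polynomial factor. Gouveia, Robinson and Thomas~\cite{GRT} proved the bound $(nN)^{1/4}$ for generic polytopes with $N$ vertices in dimension $n$. In the linear case, Kwan, Sauermann and Zhao~\cite{KSZ} constructed polytopes of dimension $N^{o(1)}$ for which the trivial bound $N$ is nearly attained.

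A second line of work avoids counting. Lee, Raghavendra and Steurer~\cite{LRS} obtained superpolynomial semidefinite lower bounds for explicit polytopes by comparing factorizations with sums of squares of low degree. Recent papers prove an exponential bound for the perfect matching polytope~\cite{OAI}, nearly exponential bounds for constraint satisfaction problems~\cite{KL}, and a bound of $2^{\Omega(n)}$ for explicit 0/1 polytopes in $\R^n$~\cite{BI}. To our knowledge, \eqref{eq:BDP} has remained the largest lower bound in terms of the dimension.

For a random 0/1 polytope with $N$ vertices, counting coefficients gives at best about $(nN)^{1/4}$. This leaves a wide gap:
\begin{center}
\emph{Can a random 0/1 polytope be almost as hard as its number of vertices allows?}
\end{center}

\subsection{Contribution}

We first improve \eqref{eq:BDP} by a factor $n^{1/4}$. Almost every $X\subseteq\{0,1\}^n$ satisfies
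\[
\xcs(\conv X)=\Omega\left(\frac{2^{n/4}}{(\log n)^{1/4}}\right)
\]
(Theorem~\ref{thm:dense}). We replace rounding by Gaussian noise and compare volumes. The noise is drawn from a subspace that respects the linear relations between the two sides of a factorization. As a result, each coefficient costs only $O(\log n)$ bits, although there are exponentially many coefficients.

We then answer the above question in the affirmative. If $X\subseteq\{0,1\}^n$ has $N$ points whose pairwise distances lie between $(1-\eps)n/2$ and $(1+\eps)n/2$, where $\eps\ge1/N$ is small, then
\[
\xcs(\conv X)\ge N^{1-O(\log\log(1/\eps)/\log(1/\eps))}
\]
(Theorem~\ref{thm:balanced}). This gives $N^{1-o(1)}$ for almost all sets of size $N=2^{o(n)}$, as $N\to\infty$. For each $\eta>0$ it also gives explicit 0/1 polytopes with $N=2^{\Omega(n)}$ vertices and semidefinite extension complexity at least $N^{1-\eta}$.

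The main technical step is Theorem~\ref{thm:smooth}. It writes a PSD-valued function on the cube, after noise, as the square of a function with rapidly decaying Fourier coefficients. The plan of factoring the noisy function and bounding the Fourier tail of the factor is that of Kothari and Lin~\cite{KL}. Building the factor one coordinate at a time, while tracking a weighted Gram matrix, is an idea of~\cite{OAI}, where the Frobenius norm is used. We track a Schatten $p$-norm with $p$ close to $1$, as in matrix hypercontractivity~\cite{BRW}. This gives decay fast enough to reach the exponent $1$.

Our second result concerns polytopes with few vertices. Neither result improves the constant $1/4$ in the exponent of \eqref{eq:BDP} as a function of $n$.

\subsection{Outline}

Section~\ref{sec:prelim} collects notation and standard facts, and Section~\ref{sec:rescale} normalizes factorizations. Section~\ref{sec:count} proves the improved counting bound. Section~\ref{sec:smooth} contains the smoothing theorem, which we apply to 0/1 polytopes in Section~\ref{sec:max}. Section~\ref{sec:final} lists open problems.

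\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. We write $|v|$ for the Euclidean norm and $d(x,y)$ for the Hamming distance. The space $\mathbb S^r$ of real symmetric $r\times r$ matrices carries the inner product $\langle A,B\rangle=\Tr[AB]$ and contains the PSD cone $\psd^r$. The operator, Frobenius and Schatten $p$-norms are $\|A\|$, $\|A\|_F$ and $\|A\|_p$. Expectations over finite sets are uniform unless stated otherwise.

\begin{definition}[Semidefinite factorization]
A \emph{rank-$r$ semidefinite factorization} of a finite nonnegative matrix $M$ consists of matrices $U_i,V_j\in\psd^r$ with $M_{ij}=\langle U_i,V_j\rangle$ for all $i,j$.
\end{definition}

\begin{theorem}[Factorization theorem, \cite{FMPTW,GPT}]\label{thm:fact}
Let $X\subseteq\R^n$ be finite with $|X|\ge2$ and $\xcs(\conv X)\le r$. Let $(f_i)$ be a finite family of affine functions that are nonnegative on $X$. Then the matrix $(f_i(x))_{i,\,x\in X}$ has a rank-$r$ semidefinite factorization.
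\end{theorem}

This is usually stated for the slacks of the facets. On $\conv X$, every $f_i$ is a nonnegative combination of those slacks, which gives the form above.

Let $g$ be a standard Gaussian vector in $\R^d$. The \emph{Gaussian width} of a compact set $T\subseteq\R^d$ is $w(T)=\E\max_{t\in T}\langle g,t\rangle$. We use four standard facts; see \cite{And,AS}.
\begin{description}
\item[(G1)] An $a\times b$ matrix with independent standard Gaussian entries has expected operator norm at most $\sqrt a+\sqrt b$.
\item[(G2)] If $|t|\le R$ for all $t\in T$, then $\max_{t\in T}\langle g,t\rangle$ exceeds $w(T)+uR$ with probability at most $e^{-u^2/2}$, for every $u\ge0$.
\item[(G3)] (Anderson) If $K$ is closed, convex and symmetric, and $\Pi$ is an orthogonal projection, then $\Pr[\Pi g\in K]\ge\Pr[g\in K]$.
\item[(G4)] (Urysohn) The volume of a compact convex set $T\subseteq\R^d$ is at most that of a ball with the same Gaussian width. In particular, it is at most $(9w(T)/d)^d$.
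\end{description}

We also need some matrix analysis; see~\cite{Bha}. For $1<p<2$, the function $A\mapsto\Tr A^p$ on positive definite matrices is convex with gradient $pA^{p-1}$, and $A\preceq B$ implies $A^{p-1}\preceq B^{p-1}$. If $A$ is diagonal with entries $a_i>0$ and $f$ is smooth on $(0,\infty)$, then
\begin{equation}\label{eq:DK}
\Big(\frac{d}{ds}f(A+sH)\Big|_{s=0}\Big)_{ij}=\frac{f(a_i)-f(a_j)}{a_i-a_j}\,H_{ij}
\end{equation}
for symmetric $H$, where the quotient means $f'(a_i)$ if $a_i=a_j$.

A scalar or matrix-valued function on $\{\pm1\}^k$ has a Fourier expansion $F=\sum_{S}\widehat F(S)\chi_S$, where $\chi_S(z)=\prod_{i\in S}z_i$. For $y\in\{\pm1\}^k$ and $|s|\le1$, let $\noise_s(y)$ be the product distribution on $\{\pm1\}^k$ with mean $sy$. The \emph{noise operator} is $T_\rho F(z)=\E_{a\sim\noise_\rho(z)}F(a)$. If $z\sim\noise_s(y)$ and $a\sim\noise_\rho(z)$, then $a\sim\noise_{s\rho}(y)$.

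Finally, the extremal property of Chebyshev polynomials shows that a real polynomial $Q$ of degree at most $d$ satisfies
\begin{equation}\label{eq:cheb}
|Q(1)|\le(2/s_0)^d\max_{|s|\le s_0}|Q(s)|\qquad(0<s_0\le1).
\end{equation}

\section{Rescaling semidefinite factorizations}\label{sec:rescale}

The rescaling theorem of \cite{BDP} bounds the operator norms of the factors by $\sqrt{r\Delta}$. We need the same bound for their traces. It follows from the determinant maximization of Kiefer and Wolfowitz~\cite{KW}. Related normalizations appear in~\cite{LRS}.

\begin{lemma}[Trace rescaling]\label{lem:trace}
If a matrix with entries in $[0,\Delta]$, where $\Delta>0$, has a rank-$r$ semidefinite factorization, then it has one in which every factor has trace at most $\sqrt{r\Delta}$.
\end{lemma}

\begin{proof}
We may assume that the matrix is nonzero. Compress all factors to the sum of the images of the $U_i$. This preserves the inner products. On that subspace, let $\bar U$ maximize the determinant over the convex hull of the $U_i$. Then $\bar U$ is nonsingular. The derivative of $\log\det$ at $\bar U$ in the direction $U_i-\bar U$ is nonpositive, so $\Tr[\bar U^{-1}U_i]\le r$. Also $\langle\bar U,V_j\rangle\le\Delta$. The factors
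\[
\sqrt{\Delta/r}\;\bar U^{-1/2}U_i\bar U^{-1/2}\qquad\text{and}\qquad\sqrt{r/\Delta}\;\bar U^{1/2}V_j\bar U^{1/2},
\]
padded with zeros, have the required properties. \qed
\end{proof}

The next lemma expresses all factors through a few of them. Such subsets are called volumetric spanners~\cite{HKM}, and the exchange argument below is that of~\cite{BMV}.

\begin{lemma}[Spanning lemma]\label{lem:span}
For every finite nonempty $\mathcal V\subseteq\R^m$ there is an $m\times2m$ matrix $\mathbf V$ with columns in $\mathcal V$ such that every $v\in\mathcal V$ equals $\mathbf Vc$ for some $c$ with $|c|\le1$.
\end{lemma}

\begin{proof}
Work inside the span of $\mathcal V$. Choose columns $v_1,\dots,v_{2m}\in\mathcal V$, with repetitions allowed, that maximize the determinant of $M=\sum_iv_iv_i^\trans$. Then $M$ is nonsingular. The numbers $v_i^\trans M^{-1}v_i$ sum to at most $m$, so one of them is at most $1/2$. Replacing that $v_i$ by $v\in\mathcal V$ multiplies the determinant by
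\[
(1-v_i^\trans M^{-1}v_i)(1+v^\trans M^{-1}v)+(v_i^\trans M^{-1}v)^2 .
\]
This factor is at most $1$, so $v^\trans M^{-1}v\le1$. Take $c=\mathbf V^\trans M^{-1}v$. \qed
\end{proof}

\section{Counting 0/1 polytopes with low semidefinite xc}\label{sec:count}

We count by packing sets of large Gaussian measure.

\begin{lemma}[Packing lemma]\label{lem:pack}
Let $d\ge2$, and let $T\subseteq\R^d$ be compact and convex with $w(T)\le Wd$. Suppose that $t_i\in T$, that the Borel sets $\Omega_i$ have standard Gaussian measure at least $1/2$, and that the sets $t_i+\Omega_i$ are pairwise disjoint. Then there are at most $(9W+18)^d$ indices $i$.
\end{lemma}

\begin{proof}
Let $B$ be the ball of radius $2\sqrt d$ about the origin. By Markov's inequality, $\Omega_i\cap B$ has Gaussian measure at least $1/4$. Its volume is therefore at least $(2\pi)^{d/2}/4\ge1$. The disjoint sets $t_i+(\Omega_i\cap B)$ lie in $T+B$, whose Gaussian width is at most $(W+2)d$. Now apply (G4). \qed
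\end{proof}

In place of the facets we use the inequalities $d(x,\cdot)\ge1$ for $x\notin X$, whose slack matrix was considered by Hrube\v s~\cite{Hru}. They determine $X$, and their slacks are at most $n$.

\begin{theorem}[Counting theorem]\label{thm:count}
There is an absolute constant $C$ such that for all integers $n\ge2$ and $r\ge\sqrt n$, at most $n^{Cr^4}$ nonempty sets $X\subseteq\{0,1\}^n$ satisfy $\xcs(\conv X)\le r$.
\end{theorem}

\begin{proof}
We may ignore the singletons and the full cube. Let $\mathcal F$ be the family of the remaining sets with $\xcs(\conv X)\le r$.

Fix $X\in\mathcal F$. For $x\notin X$, the function $y\mapsto d(x,y)-1$ is affine on the cube and takes values in $[0,n]$ on $X$. Theorem~\ref{thm:fact} and Lemma~\ref{lem:trace} give $U_x^X,V_y^X\in\psd^r$ of trace at most $\sqrt{rn}$ with $\langle U^X_x,V^X_y\rangle=d(x,y)-1$ for $x\notin X$ and $y\in X$. Identify $\mathbb S^r\oplus\R^{n+1}$ isometrically with $\R^m$, where $m=\binom{r+1}2+n+1\le3r^2$, and put
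\[
u_x^X=\big(U_x^X,\;x-\tfrac12\mathbf 1,\;1-\tfrac n2\big),\qquad v_y^X=\big(V_y^X,\;2y-\mathbf 1,\;1\big).
\]
The last $n+1$ coordinates contribute $1-d(x,y)$ to the inner product. PSD matrices have nonnegative inner products, so for $X,X'\in\mathcal F$ we obtain
\begin{equation}\label{eq:sep}
\langle u_x^X,v_y^X\rangle=0\quad(x\notin X,\ y\in X),\qquad
\langle u_y^{X'},v_y^X\rangle\ge1\quad(y\in X\setminus X').
\end{equation}

All these vectors lie in the symmetric convex body
\[
\mathcal B=\{(A,z)\in\mathbb S^r\oplus\R^{n+1}:\ \|A\|_1\le\sqrt{rn},\ |z|\le n\}.
\]
Write $\|g\|_*=\max_{b\in\mathcal B}\langle g,b\rangle$. A standard Gaussian element of $\mathbb S^r$ is the symmetric part of a standard Gaussian matrix. Hence (G1) gives
\[
w(\mathcal B)\le2r\sqrt n+n\sqrt{n+1}\le3n\sqrt m .
\]
Every point of $\mathcal B$ has norm at most $n\sqrt m$, so by (G2) a standard Gaussian $g\in\R^m$ satisfies
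\begin{equation}\label{eq:tail}
\Pr\big[\|g\|_*>5n^2\sqrt m\big]\le e^{-2n^2}.
\end{equation}

Lemma~\ref{lem:span} gives $m\times2m$ matrices $\mathbf U_X,\mathbf V_X$ with columns in $\mathcal B$ such that
\[
\mathbf U_X^\trans\mathbf V_X=0,\qquad u_x^X=\mathbf U_Xb_x^X,\qquad v_y^X=\mathbf V_Xc_y^X,\qquad|b_x^X|,|c_y^X|\le1 .
\]
We first sort the members of $\mathcal F$ into coarse classes.

\begin{numclaim}\label{cl:coarse}
There is $\mathcal F_0\subseteq\mathcal F$ of size at most $(700n)^{4m^2}$ such that for every $X\in\mathcal F$ some $X_0\in\mathcal F_0$ satisfies
\begin{equation}\label{eq:close}
\|\mathbf U_X-\mathbf U_{X_0}\|\le1\quad\text{and}\quad\|\mathbf V_X-\mathbf V_{X_0}\|\le1 .
\end{equation}
\end{numclaim}

\noindent\emph{Proof of claim.}
Let $\Omega$ be the set of pairs of $m\times2m$ matrices of operator norm at most $12\sqrt m$. By (G1) and Markov's inequality, it has Gaussian measure at least $1/2$. Let $\mathcal F_0$ be a maximal subfamily for which the sets $24\sqrt m\,(\mathbf U_X,\mathbf V_X)+\Omega$ are pairwise disjoint. Maximality gives \eqref{eq:close}. The centers lie in $24\sqrt m\,\mathcal B^{4m}$, whose Gaussian width is at most $72n\cdot4m^2$. Lemma~\ref{lem:pack} bounds $|\mathcal F_0|$ as claimed. \hfill$\blacklozenge$

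\begin{numclaim}\label{cl:fine}
For each $X_0\in\mathcal F_0$, at most $(320n^2)^{4m^2}$ sets $X\in\mathcal F$ satisfy \eqref{eq:close}.
\end{numclaim}

\noindent\emph{Proof of claim.}
Write $\mathbf U_0,\mathbf V_0$ for the matrices of $X_0$. For $X$ satisfying \eqref{eq:close}, put $F_X=\mathbf U_X-\mathbf U_0$ and $E_X=\mathbf V_X-\mathbf V_0$. In the space of triples of matrices of sizes $m\times2m$, $m\times2m$ and $2m\times2m$, with the Frobenius inner product, consider
\[
\mathcal L=\{(Z_1,Z_2,Z_3):\ Z_1^\trans\mathbf V_0+\mathbf U_0^\trans Z_2+Z_3=0\}.
\]
This subspace has dimension $4m^2$. Since $\mathbf U_X^\trans\mathbf V_X=\mathbf U_0^\trans\mathbf V_0=0$, it contains
\[
t_X=(F_X,\;E_X,\;F_X^\trans E_X).
\]
Each of these three matrices has rank at most $m$ and operator norm at most $1$, so $|t_X|\le\sqrt{3m}$.

Let $\Omega_X$ consist of the $Z\in\mathcal L$ such that $\|Z_i\|\le30\sqrt m$ for $i=1,2,3$ and
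\[
\|Z_1b_x^X\|_*\le5n^2\sqrt m\quad(x\notin X),\qquad\|Z_2c_y^X\|_*\le5n^2\sqrt m\quad(y\in X).
\]
These inequalities define a closed symmetric convex set of triples. By (G1), Markov's inequality and \eqref{eq:tail}, a standard Gaussian triple violates one of them with probability at most $3/10+2^ne^{-2n^2}<1/2$. By (G3), $\Omega_X$ has standard Gaussian measure at least $1/2$ in $\mathcal L$.

Put $\sigma=40n^2\sqrt m$. We show that the sets $\sigma t_X+\Omega_X$ are pairwise disjoint. Suppose that $\sigma t_X+Z=\sigma t_{X'}+Z'$ with $X\ne X'$, $Z\in\Omega_X$ and $Z'\in\Omega_{X'}$. By symmetry we may assume that there is $y\in X\setminus X'$. Let $b=b_y^{X'}$, $c=c_y^X$, $u=\mathbf U_{X'}b$ and $v=\mathbf V_Xc$. Since $u^\trans\mathbf V_{X'}=0$, \eqref{eq:sep} gives
\[
\sigma\le\sigma\,u^\trans v=\sigma\,u^\trans(E_X-E_{X'})c=u^\trans Z_2'c-u^\trans Z_2c .
\]
As $u\in\mathcal B$, we have $|u^\trans Z_2c|\le5n^2\sqrt m$. For the other term, substitute $u=(\mathbf U_0+F_{X'})b$, the equation defining $\mathcal L$, and $\mathbf V_0c=v-E_Xc$. This yields
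\[
u^\trans Z_2'c=-(Z_1'b)^\trans v+(Z_1'b)^\trans E_Xc-b^\trans Z_3'c+(F_{X'}b)^\trans Z_2'c .
\]
The first summand has absolute value at most $5n^2\sqrt m$ because $v\in\mathcal B$. Each of the other three has absolute value at most $30\sqrt m$. Thus $\sigma\le(10n^2+90)\sqrt m$, which is false for $n\ge2$.

The points $\sigma t_X$ lie in a ball of $\mathcal L$ of radius $\sigma\sqrt{3m}$, whose Gaussian width is at most $35n^2\cdot4m^2$. Lemma~\ref{lem:pack} proves the claim. \hfill$\blacklozenge$

\medskip
Together, the two claims give $|\mathcal F|\le n^{O(m^2)}=n^{O(r^4)}$. \qed
\end{proof}

\begin{theorem}\label{thm:dense}
There is an absolute constant $c>0$ such that for all large $n$, all but at most $2^{2^{n-1}}$ of the nonempty sets $X\subseteq\{0,1\}^n$ satisfy
\[
\xcs(\conv X)\ge c\,\frac{2^{n/4}}{(\log n)^{1/4}} .
\]
\end{theorem}

\begin{proof}
Choose $c$ with $Cc^4\le(\log2)/2$, and apply Theorem~\ref{thm:count} with $r$ equal to the integer part of the right-hand side. \qed
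\end{proof}

\section{Smoothing semidefinite factorizations}\label{sec:smooth}

To get past the fourth root, we show that a noisy PSD-valued function is close to a square of low degree. The following theorem makes this precise.

\begin{theorem}[Smoothing theorem]\label{thm:smooth}
Let $1<p<2$, $0<\rho\le1/2$ and $\kappa\ge1$ satisfy
\begin{equation}\label{eq:cond}
16\kappa^p\rho^2\le p-1,
\end{equation}
and let $q=p/(p-1)$. For every $U:\{\pm1\}^k\to\psd^r$ there is a matrix-valued function $R$ on $\{\pm1\}^k$ such that $T_\rho U(z)=R(z)^\trans R(z)$ for all $z$ and, for every $\lambda>0$,
\[
\sum_S\lambda^{|S|}\|\widehat R(S)\|_F^2\le r^{1/q}\big(1+(\lambda/\kappa)^q\big)^{k/q}\max_a\Tr U(a).
\]
\end{theorem}

We begin with a single coordinate.

\begin{lemma}[Two-point inequality]\label{lem:two}
Let $p,\rho,\kappa$ be as in Theorem~\ref{thm:smooth}, let $A_+,A_-\in\psd^d$, and put $A(s)=\frac{1+s}2A_++\frac{1-s}2A_-$. Define symmetric matrices $R_0,R_1$ by $R_0\pm R_1=A(\pm\rho)^{1/2}$. Then
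\[
\Tr\big[(R_0^2+\kappa R_1^2)^p\big]\le\tfrac12\big(\Tr A_+^p+\Tr A_-^p\big).
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $A_+$ and $A_-$ are positive definite. Write $A(s)=A+sH$, $\phi(s)=\Tr A(s)^p$ and $M=R_0^2+\kappa R_1^2$. Since $R_0^2+R_1^2=A$, we have $M=A+(\kappa-1)R_1^2\preceq\kappa A$. Convexity and monotonicity give
\begin{equation}\label{eq:two1}
\Tr M^p-\phi(0)\le p(\kappa-1)\Tr[M^{p-1}R_1^2]\le p\kappa^p\Tr[A^{p-1}R_1^2].
\end{equation}

Let $Y(s)$ be the derivative of $A(s)^{1/2}$. Work in an eigenbasis of $A(s)$, with eigenvalues $a_i$. By \eqref{eq:DK} we have $Y(s)_{ij}=H_{ij}/(\sqrt{a_i}+\sqrt{a_j})$ and
\begin{align*}
\phi''(s)=p\sum_{i,j}H_{ij}^2\,\frac{a_i^{p-1}-a_j^{p-1}}{a_i-a_j}
&\ge p(p-1)\sum_{i,j}H_{ij}^2\max(a_i,a_j)^{p-2}\\
&\ge p(p-1)\Tr[A(s)^{p-1}Y(s)^2].
\end{align*}
For $|s|\le1/2$ we have $A\preceq2A(s)$, and hence $A^{p-1}\preceq2A(s)^{p-1}$. Since $R_1=\frac12\int_{-\rho}^\rho Y(s)\,ds$, the Cauchy--Schwarz inequality yields
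\begin{equation}\label{eq:two2}
\Tr[A^{p-1}R_1^2]\le\frac\rho2\int_{-\rho}^\rho\Tr[A^{p-1}Y(s)^2]\,ds\le\frac{\rho}{p(p-1)}\int_{-\rho}^\rho\phi''(s)\,ds .
\end{equation}

Next we check that $\phi''$ is convex on $[-1,1]$. There is $c_p>0$ such that $t^{p-1}=c_p\int_0^\infty\big(\frac1u-\frac1{t+u}\big)u^{p-1}du$ for all $t>0$. Inserting this into the formula for $\phi''$ gives
\[
\phi''(s)=p\,c_p\int_0^\infty\Tr\big[\big((A(s)+uI)^{-1}H\big)^2\big]\,u^{p-1}\,du .
\]
The trace equals $\sum_i\mu_i^2/(1+s\mu_i)^2$, where $\mu_i\in(-1,1)$ are the eigenvalues of $(A+uI)^{-1/2}H(A+uI)^{-1/2}$. Each summand is convex in $s$.

Consequently $\psi(s)=\phi''(s)+\phi''(-s)$ is nonnegative and nondecreasing on $[0,1]$. Hence $\int_{-\rho}^\rho\phi''\le\rho\,\psi(1/2)$, while
\[
\gamma:=\frac{\phi(1)+\phi(-1)}2-\phi(0)=\frac12\int_0^1(1-s)\psi(s)\,ds\ge\frac{\psi(1/2)}{16}.
\]
Combining these bounds with \eqref{eq:two1}, \eqref{eq:two2} and \eqref{eq:cond}, we obtain
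\[
\Tr M^p-\phi(0)\le\frac{16\kappa^p\rho^2}{p-1}\,\gamma\le\gamma ,
\]
which is the assertion. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:smooth}]
In the setting of Lemma~\ref{lem:two}, define
\[
G=\begin{pmatrix}R_0\\ \sqrt\kappa\,R_1\end{pmatrix}\begin{pmatrix}R_0&\ \sqrt\kappa\,R_1\end{pmatrix}\in\psd^{2d},\qquad
J_d(t)=\begin{pmatrix}I_d\\ \kappa^{-1/2}\,t\,I_d\end{pmatrix}.
\]
The nonzero eigenvalues of $G$ are those of $R_0^2+\kappa R_1^2$. Therefore
\begin{equation}\label{eq:step}
J_d(t)^\trans G\,J_d(t)=A(\rho t)\quad(t=\pm1),\qquad\Tr G^p\le\tfrac12\big(\Tr A_+^p+\Tr A_-^p\big).
\end{equation}

We apply this construction to the coordinates in turn. Let $G_0=U$. For $j=1,\dots,k$ and each $a_{>j}=(a_{j+1},\dots,a_k)$, let $G_j(a_{>j})\in\psd^{2^jr}$ be the matrix $G$ obtained from $A_\pm=G_{j-1}(\pm1,a_{>j})$. With $d=2^{j-1}r$, \eqref{eq:step} gives
\[
J_d(z_j)^\trans G_j(a_{>j})\,J_d(z_j)=\E_{a_j\sim\noise_\rho(z_j)}G_{j-1}(a_j,a_{>j})
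\]
and $\E\Tr G_j^p\le\E\Tr G_{j-1}^p$. Let $J(z)=J_{2^{k-1}r}(z_k)\cdots J_r(z_1)$. This is a column of blocks $\kappa^{-|S|/2}\chi_S(z)I_r$, indexed by the subsets $S$ of $\{1,\dots,k\}$. Composing the $k$ steps gives
\[
J(z)^\trans G_k\,J(z)=T_\rho U(z),\qquad\|G_k\|_p\le(\E\Tr U^p)^{1/p}\le\max_a\Tr U(a).
\]
Set $R(z)=G_k^{1/2}J(z)$, and let $\Lambda$ be block diagonal with blocks $(\lambda/\kappa)^{|S|}I_r$. By H\"older's inequality,
\[
\sum_S\lambda^{|S|}\|\widehat R(S)\|_F^2=\Tr[G_k\Lambda]\le\|G_k\|_p\|\Lambda\|_q .
\]
Finally, $\|\Lambda\|_q^q=r(1+(\lambda/\kappa)^q)^k$. \qed
\end{proof}

\section{0/1 polytopes with nearly maximal semidefinite xc}\label{sec:max}

\begin{definition}[Balanced set]
A set $X\subseteq\{0,1\}^n$ is \emph{$\eps$-balanced} if $|d(x,x')-n/2|\le\eps n/2$ for all distinct $x,x'\in X$.
\end{definition}

The lower bound comes from tilting a random valid inequality towards a vertex. For small tilts, the average slack is almost exactly a linear function of the tilt. If the factorization is small, Theorem~\ref{thm:smooth} approximates this average by a nonnegative polynomial of low degree. The approximation is accurate enough to extend to a tilt at which the linear function is negative, which is impossible.

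\begin{theorem}\label{thm:balanced}
There are absolute constants $C,\eps_0>0$ with the following property. If $X\subseteq\{0,1\}^n$ is $\eps$-balanced, $N=|X|$ and $1/N\le\eps\le\eps_0$, then
\begin{equation}\label{eq:main}
\xcs(\conv X)\ge N^{\,1-C\log\log(1/\eps)/\log(1/\eps)} .
\end{equation}
\end{theorem}

\begin{proof}
Let $r=\xcs(\conv X)\le N$, $\ell=\log(1/\eps)$ and $L=\log N\ge\ell$. We use the parameters
\begin{gather*}
k=\lceil4L/\eps^2\rceil,\qquad\theta=4\eps k,\qquad\rho=8\eps,\qquad D=\lceil14L/\ell\rceil,\qquad s_0=\frac1{400\ell},\\
p=1+\frac1\ell,\qquad\kappa=\frac1{8000\,\ell\eps^2},\qquad\lambda=\frac\kappa{e^2},\qquad\omega=\frac2\lambda .
\end{gather*}
Take $\eps_0$ so small that $\ell\ge3$, $\rho\le1/2$, $\kappa\ge1$ and $\omega\le\eps$. Note that
\begin{equation}\label{eq:par}
4L\le\eps^2k\le5L,\qquad\eps^D\le N^{-14},\qquad D\le15L/\ell,\qquad\omega s_0^2\le\eps^2/\ell .
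\end{equation}

We first pass to dimension $k$. Sample $k$ coordinates independently and uniformly, and write them in $\pm1$ form. For two distinct points of $X$, the inner product of their images has mean of absolute value at most $\eps k$. By Hoeffding's inequality, it deviates from its mean by more than $\eps k$ with probability at most $2e^{-\eps^2k/2}\le2N^{-2}$. A union bound gives an affine map that sends $X$ bijectively to a set $Y\subseteq\{\pm1\}^k$ with
\begin{equation}\label{eq:orth}
|\langle y,y'\rangle|\le2\eps k\qquad\text{for all distinct }y,y'\in Y .
\end{equation}

Call $a\in\{\pm1\}^k$ \emph{good} if $|\langle a,y\rangle|\le\theta$ for all $y\in Y$. Put $f_a(y)=1-\langle a,y\rangle/\theta$ if $a$ is good, and $f_a=0$ otherwise. These functions pull back to affine functions with values in $[0,2]$ on $X$. Apply Theorem~\ref{thm:fact} and Lemma~\ref{lem:trace}, and move a scalar from one side to the other. We obtain $U(a),V_y\in\psd^r$ with
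\[
\langle U(a),V_y\rangle=f_a(y),\qquad\Tr U(a)\le2,\qquad\Tr V_y\le r .
\]

We have $\kappa^{p-1}\le\eps^{-2/\ell}=e^2$, so $16\kappa^p\rho^2\le1024e^2/(8000\ell)\le p-1$. Thus Theorem~\ref{thm:smooth} applies, with $q=\ell+1$ and $(\lambda/\kappa)^q\le\eps^2$. It gives $T_\rho U=R^\trans R$ with
\begin{equation}\label{eq:weight}
\sum_W\lambda^{|W|}\|\widehat R(W)\|_F^2\le2N^{1/\ell}e^{\eps^2k/\ell}\le2N^{6/\ell}.
\end{equation}
Let $\E_s$ denote expectation over a uniform $y\in Y$ and $z\sim\noise_s(y)$. Define
\[
\Phi(s)=\E_s\langle T_\rho U(z),V_y\rangle=\E_s\|R(z)V_y^{1/2}\|_F^2 .
\]

\begin{numclaim}\label{cl:linear}
For $|s|\le1/4$ we have $|\Phi(s)-(1-2s)|\le N^{-6}$.
\end{numclaim}

\noindent\emph{Proof of claim.}
The value $\Phi(s)$ is the mean of $f_a(y)$ for uniform $y\in Y$ and $a\sim\noise_{s\rho}(y)$. Fix $y$. The mean of $1-\langle a,y\rangle/\theta$ is $1-s\rho k/\theta=1-2s$. For each $y'\in Y$, the mean of $\langle a,y'\rangle$ has absolute value at most $|s|\rho k\le\theta/2$. By Hoeffding's inequality, $a$ fails to be good with probability at most $2Ne^{-\theta^2/(8k)}\le2N^{-7}$. Since always $|1-\langle a,y\rangle/\theta|\le1+1/(4\eps)\le N/2$, the claim follows. \hfill$\blacklozenge$

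\medskip
The next claim uses \eqref{eq:orth} to gain a factor of almost $N$ on the terms of high degree.

\begin{numclaim}\label{cl:high}
Let $|s|\le s_0$, and let $F:\{\pm1\}^k\to\R$ satisfy $\widehat F(W)=0$ for $|W|\le2D$. Then
\[
\E_sF(z)^2\le2N^{5/\ell-1}\sum_W\lambda^{|W|}\widehat F(W)^2 .
\]
\end{numclaim}

\noindent\emph{Proof of claim.}
Put $\zeta=\omega s^2\le\eps^2/\ell$, so that $(1+\zeta)^k\le N^{5/\ell}$. For a family $\mathcal S$ of subsets of $\{1,\dots,k\}$, define the $Y\times Y$ matrix
\[
\Gamma_{\mathcal S}(y,y')=\frac1N\sum_{S\in\mathcal S}\zeta^{|S|}\chi_S(y)\chi_S(y').
\]
It equals $BB^\trans$, where $B_{y,S}=N^{-1/2}(\sqrt\omega\,s)^{|S|}\chi_S(y)$. Hence all real coefficients $b_S$ satisfy
\begin{equation}\label{eq:gram}
\E_{y\in Y}\Big(\sum_{S\in\mathcal S}b_S\,s^{|S|}\chi_S(y)\Big)^2\le\|\Gamma_{\mathcal S}\|\sum_{S\in\mathcal S}\omega^{-|S|}b_S^2 .
\end{equation}
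Every entry of $\Gamma_{\mathcal S}$ has absolute value at most $N^{5/\ell-1}$. So $\|\Gamma_{\mathcal S}\|\le N^{5/\ell}$ for every $\mathcal S$.

Now let $\mathcal S=\{S:|S|>D\}$ and $y\ne y'$. The sum $K_j=\sum_{|S|=j}\chi_S(y)\chi_S(y')$ is the coefficient of $t^j$ in $\prod_i(1+ty_iy_i')$. For complex $t$ with $|t|=\eps$ we have $|1+ty_iy'_i|^2\le\exp(2y_iy_i'\,\mathrm{Re}\,t+\eps^2)$. By \eqref{eq:par} and \eqref{eq:orth},
\[
\Big|\prod_i(1+ty_iy_i')\Big|\le\exp\big(\eps|\langle y,y'\rangle|+\eps^2k/2\big)\le N^{13}.
\]
Cauchy's estimate gives $|K_j|\le N^{13}\eps^{-j}$, and therefore
\[
|\Gamma_{\mathcal S}(y,y')|\le N^{12}\sum_{j>D}\eps^j\le N^{12}\eps^D\le N^{-2}.
\]
Summing along a row shows that $\|\Gamma_{\mathcal S}\|\le2N^{5/\ell-1}$ for this family.

Given $y$, write $z=sy+\xi$. The $\xi_i$ are independent with mean $0$ and variance $1-s^2\le1$. Expanding $F$ in the orthogonal monomials $\prod_{i\in T}\xi_i$ gives
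\[
\E_sF(z)^2\le\sum_T\E_{y\in Y}\Big(\sum_{S:\,S\cap T=\emptyset}\widehat F(S\cup T)\,s^{|S|}\chi_S(y)\Big)^2 .
\]
If $|T|\le D$, only sets with $|S|>D$ contribute, and we apply \eqref{eq:gram} with the bound $2N^{5/\ell-1}$. If $|T|>D$, we apply it with the bound $N^{5/\ell}$ and use $\omega^{-|T|}\ge\eps^{-D}\ge N$. In both cases the term of $T$ is at most
\[
2N^{5/\ell-1}\sum_{S:\,S\cap T=\emptyset}\omega^{-|S|-|T|}\,\widehat F(S\cup T)^2 .
\]
Each set $W$ is a disjoint union $S\cup T$ in $2^{|W|}$ ways, and $2/\omega=\lambda$. Summing over $T$ proves the claim. \hfill$\blacklozenge$

\medskip
Write $R=R_{\rm lo}+R_{\rm hi}$, where $R_{\rm lo}$ collects the Fourier terms of degree at most $2D$. Apply Claim~\ref{cl:high} to each entry of $R_{\rm hi}$. Using $\|V_y\|\le r$ and \eqref{eq:weight}, we find for $|s|\le s_0$ that
\[
\E_s\|R_{\rm hi}(z)V_y^{1/2}\|_F^2\le\delta^2,\qquad\text{where }\delta=\big(4rN^{11/\ell-1}\big)^{1/2}.
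\]
We show that
\begin{equation}\label{eq:delta}
\delta\ge\tfrac15(800\ell)^{-4D}.
\end{equation}
For this we may assume $\delta\le1$. The function
\[
P(s)=\E_s\|R_{\rm lo}(z)V_y^{1/2}\|_F^2
\]
is a polynomial in $s$ of degree at most $4D$, and $P(1)\ge0$. For $|s|\le s_0$, the triangle inequality gives $|P(s)^{1/2}-\Phi(s)^{1/2}|\le\delta$. Since $\Phi(s)\le2$, it follows that $|P(s)-\Phi(s)|\le4\delta$. By Claim~\ref{cl:linear} and $N^{-6}\le\delta$, the polynomial $Q(s)=P(s)-(1-2s)$ satisfies $|Q(s)|\le5\delta$ for $|s|\le s_0$. On the other hand, $Q(1)\ge1$. Now \eqref{eq:cheb} gives \eqref{eq:delta}.

Solving \eqref{eq:delta} for $r$ and using $D\le15L/\ell$, we obtain
\[
r\ge\tfrac1{100}\,N^{\,1-(11+120\log(800\ell))/\ell}.
\]
Since $N^{1/\ell}\ge e$ and $\ell\ge3$, this is at least $N^{1-C(\log\ell)/\ell}$ for an absolute constant $C$. \qed
\end{proof}

Random sets of subexponential size are balanced, so the theorem determines their exponent.

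\begin{corollary}[Random 0/1 polytopes]\label{cor:random}
Let $X$ be a uniformly random $N$-element subset of $\{0,1\}^n$, and suppose that $\eps=\max\{1/N,\sqrt{6(\log N)/n}\}\le\eps_0$. Then \eqref{eq:main} holds with probability at least $1-1/N$. In particular, if $N\to\infty$ and $\log N=o(n)$, then with probability tending to $1$,
\[
\xcs(\conv X)=N^{1-o(1)} .
\]
\end{corollary}

\begin{proof}
By Hoeffding's inequality, two independent uniform points violate the balance condition with probability at most $2e^{-\eps^2n/2}\le2N^{-3}$. Equal points violate it, so conditioning on distinctness only lowers this probability. Take a union bound over the $\binom N2$ pairs and apply Theorem~\ref{thm:balanced}. The upper bound $N$ always holds. \qed
\end{proof}

\begin{corollary}[Explicit 0/1 polytopes]\label{cor:explicit}
For every $\eta>0$ there are $c>0$ and an explicit infinite family of binary linear codes $X\subseteq\{0,1\}^n$ with $|X|\ge2^{cn}$ and $\xcs(\conv X)\ge|X|^{1-\eta}$.
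\end{corollary}

\begin{proof}
For every fixed $\eps>0$, one can compute in time polynomial in $j$ a generator matrix of an $\eps$-balanced binary linear code of dimension $j$ and length $O_\eps(j)$; see~\cite{TS}. Fix $\eps\le\eps_0$ so small that the exponent in \eqref{eq:main} is at least $1-\eta$, and let $j$ grow. \qed
\end{proof}

\section{Final remarks}\label{sec:final}

The two arguments cover opposite ends of the range of densities. Theorem~\ref{thm:count} draws on the number of 0/1 polytopes and is strongest for dense vertex sets. Theorem~\ref{thm:balanced} uses only the pairwise distances within one polytope, and it needs a sparse vertex set. We were not able to settle the following questions.

\begin{problem}
Is there $\delta>0$ such that for infinitely many $n$ some 0/1 polytope in $\R^n$ has semidefinite extension complexity at least $2^{(1/4+\delta)n}$?
\end{problem}

\begin{problem}
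Can the factor $(\log n)^{1/4}$ be removed from Theorem~\ref{thm:dense}? The obstacle in our proof is that the inequalities $d(x,\cdot)\ge1$ have slacks of order $n$, while they cut off $x$ by only $1$.
\end{problem}

\begin{problem}
For fixed $0<c<1$, what is the semidefinite extension complexity of a random 0/1 polytope with $N=2^{cn}$ vertices? Corollary~\ref{cor:random} shows that its exponent, relative to $N$, tends to $1$ as $c\to0$.
\end{problem}

\begin{thebibliography}{99}

\bibitem{And}
T.~W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} 6:170--176, 1955.

\bibitem{AS}
G.~Aubrun and S.~J. Szarek. \emph{Alice and Bob Meet Banach}. American Mathematical Society, 2017.

\bibitem{AKW}
G.~Averkov, V.~Kaibel and S.~Weltge. Maximum semidefinite and linear extension complexity of families of polytopes. \emph{Math. Program.} 167, 2018. arXiv:1605.08538.

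\bibitem{BRW}
A.~Ben-Aroya, O.~Regev and R.~de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. \emph{Proc. FOCS}, 2008.

\bibitem{BMV}
A.~Bhaskara, S.~Mahabadi and A.~Vakilian. Tight bounds for volumetric spanners and applications. \emph{Proc. NeurIPS}, 2023.

\bibitem{Bha}
R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem{BDP}
J.~Bri\"et, D.~Dadush and S.~Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. \emph{Math. Program.} 153:179--199, 2015. arXiv:1305.3268.

\bibitem{BI}
\emph{Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence}. arXiv:2612.35578, 2026.

\bibitem{FMPTW}
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary and R.~de Wolf. Linear vs.\ semidefinite extended formulations: exponential separation and strong lower bounds. \emph{Proc. STOC}, 2012.

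\bibitem{GPT}
J.~Gouveia, P.~A. Parrilo and R.~R. Thomas. Lifts of convex sets and cone factorizations. \emph{Math. Oper. Res.} 38:248--264, 2013.

\bibitem{GRT}
J.~Gouveia, R.~Z. Robinson and R.~R. Thomas. Worst-case results for positive semidefinite rank. \emph{Math. Program.} 153, 2015. arXiv:1305.4600.

\bibitem{HKM}
E.~Hazan, Z.~Karnin and R.~Meka. Volumetric spanners: an efficient exploration basis for learning. \emph{Proc. COLT}, 2014.

\bibitem{Hru}
P.~Hrube\v s. On the nonnegative rank of distance matrices. \emph{Inform. Process. Lett.} 112:457--461, 2012.

\bibitem{KW}
J.~Kiefer and J.~Wolfowitz. The equivalence of two extremum problems. \emph{Canad. J. Math.} 12:363--366, 1960.

\bibitem{KL}
P.~K. Kothari and A.~D. Lin. Exponential lower bounds on semidefinite programming relaxations for CSPs. arXiv:2612.02300, 2026.

\bibitem{KSZ}
M.~Kwan, L.~Sauermann and Y.~Zhao. Extension complexity of low-dimensional polytopes. \emph{Trans. Amer. Math. Soc.} 375, 2022. arXiv:2006.08836.

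\bibitem{LRS}
J.~R. Lee, P.~Raghavendra and D.~Steurer. Lower bounds on the size of semidefinite programming relaxations. \emph{Proc. STOC}, 2015.

\bibitem{OAI}
OpenAI. Exponential PSD rank of positively shifted matching matrices. Preprint, October 2026. \texttt{github.com/openai/math}.

\bibitem{Rot}
T.~Rothvo\ss. Some 0/1 polytopes need exponential size extended formulations. \emph{Math. Program.} 142:255--268, 2013.

\bibitem{TS}
A.~Ta-Shma. Explicit, almost optimal, epsilon-balanced codes. \emph{Proc. STOC}, 2017.

\bibitem{Yan}
M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J. Comput. System Sci.} 43:441--466, 1991.

\end{thebibliography}

\end{document}
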